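\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\quotedname}{}
\newtheorem*{quotedinner}{\quotedname}
\newenvironment{quoted}[1]{\renewcommand{\quotedname}{#1}\begin{quotedinner}}{\end{quotedinner}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\E}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cI}{\mathcal I}
\newcommand{\I}{\mathrm i}
\newcommand{\eps}{\varepsilon}
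\newcommand{\euc}{\omega_{\mathrm{euc}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\pardeg}{pardeg}
\DeclareMathOperator{\ParHom}{ParHom}
\DeclareMathOperator{\SParHom}{SParHom}

\title[A Torelli Theorem for Higgs Bundle Moduli Spaces]{Periods and a Torelli Theorem for Parabolic Higgs Bundle Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the periods of the Hitchin metric on moduli spaces of parabolic $\SL(r,\C)$-Higgs bundles of any genus, rank and flag type. We give closed formulas for the three K\"ahler classes, extending the affine variation theorem and the four-dimensional calculations of Dimakis, Fredrickson and Yae. When semistability equals stability, we prove that the Hitchin metric is the only complete hyperk\"ahler metric with its holomorphic symplectic form and K\"ahler class, up to a flow along the Hitchin fibers. No asymptotic condition is imposed. In genus at least two and for generic weights we show that every K\"ahler class is attained, so every complete hyperk\"ahler metric on the holomorphic symplectic manifold is a rescaled Hitchin metric. The same method realizes every ALG gravitational instanton of type $D_4$ as a Hitchin moduli space.
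\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A moduli space of parabolic $\SL(r,\C)$-Higgs bundles carries a hyperk\"ahler metric with K\"ahler forms $\omega_1,\omega_2,\omega_3$. Dimakis, Fredrickson and Yae \cite{DFY26} proved, under a coprimality hypothesis, that the classes $[\omega_s]$ are affine functions of the parabolic weights and the residues. They determined these functions for three families of real dimension four, and showed that there the period map is onto outside a set of codimension two. We take up three questions in every dimension: what the periods are, to what extent they determine the metric, and which values they take.

Fix a compact connected Riemann surface $C$ of genus $g$, a nonempty finite set $D=\{p_i\}\subset C$, a rank $r\geq2$ and a line bundle $\mathcal L$ of degree $d$. At each $p_i$ fix positive multiplicities $m_i^{(k)}$ with sum $r$, and residues $\sigma_i^{(k)}\in\C$ with $\sum_km_i^{(k)}\sigma_i^{(k)}=0$. A \emph{Higgs bundle} consists of a rank-$r$ bundle $E$ with $\det E\cong\mathcal L$, a trace-free field $\varphi\in H^0(\End E\otimes K_C(D))$, and flags
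\[
 0\subset F_i^{(0)}\subset F_i^{(1)}\subset\cdots\subset E_{p_i}
\]
preserved by the residue of $\varphi$. The graded piece $\gr F_i^{(k)}$ has dimension $m_i^{(k)}$, and the residue acts on it as the scalar $\sigma_i^{(k)}$. The \emph{weight domain} $\cW_\sigma$ is the set of real $\alpha=(\alpha_i^{(k)})$ satisfying
\begin{gather}
 d+\sum_{i,k}m_i^{(k)}\alpha_i^{(k)}=0,\label{eq:degree}\\
 0<\alpha_i^{(k)}-\alpha_i^{(k')}<1\quad\text{whenever }k<k'\text{ and }\sigma_i^{(k)}=\sigma_i^{(k')}.\label{eq:order}
\end{gather}
In \cite{DFY26} these inequalities are imposed for all $k<k'$. We let weights with different residues collide, which is needed for surjectivity. If an invariant subbundle $S$ has graded dimensions $s_i^{(k)}$, put $\pardeg_\alpha S=\deg S+\sum s_i^{(k)}\alpha_i^{(k)}$. A Higgs bundle is stable (semistable) if this number is negative (nonpositive) for all invariant $0\neq S\neq E$. Let $\cM(\alpha,\sigma)$ be the moduli space of stable Higgs bundles, and let $\Omega=\omega_2+\I\omega_3$ be its holomorphic symplectic form.

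The universal bundle $\E$ exists at least projectively, so we have rational classes
\[
 \Theta=\frac1{2r}\,c_2(\End\E)/[C],\qquad
 \lambda_i^{(k)}=c_1\bigl(\gr F_i^{(k)}\bigr)-\frac{m_i^{(k)}}r\,c_1(\E_{p_i})
\]
in $H^2(\cM(\alpha,\sigma))$. For any $\alpha'$ satisfying \eqref{eq:degree}, write
\[
 \kappa(\alpha')=\Theta-\sum_{i,k}\alpha_i'^{(k)}\lambda_i^{(k)}.
\]

\begin{quoted}{Theorem~\ref{thm:periods}}
For all $\sigma$ and all $\alpha\in\cW_\sigma$,
\[
 [\omega_1]=4\pi^2\kappa(\alpha),\qquad [\Omega]=-8\pi^2\sum_{i,k}\sigma_i^{(k)}\lambda_i^{(k)}.
\]
\end{quoted}

The classes $\Theta$ and $\lambda_i^{(k)}$ are defined on the whole family of moduli spaces. The formula therefore contains the affine variation theorem \cite[Theorem~5.5]{DFY26}, and it identifies the constant term as $4\pi^2\Theta$.

Our main result is that $\Omega$ and $[\omega_1]$ determine the metric. Call a K\"ahler form $\omega$ on a holomorphic symplectic manifold $(M,\Omega)$ \emph{compatible} if $(\omega,\Re\Omega,\Im\Omega)$ is a hyperk\"ahler triple. For a holomorphic vector field $X$, let $e^X$ denote its time-one flow.

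\begin{quoted}{Theorem~\ref{thm:torelli}}
Suppose that every $\alpha$-semistable Higgs bundle is stable. If $\omega'$ is a complete compatible K\"ahler form on $(\cM(\alpha,\sigma),\Omega)$ with $[\omega']=[\omega_1]$, then $\omega'=(e^X)^*\omega_1$ for a holomorphic symplectic vector field $X$ tangent to the Hitchin fibers.
\end{quoted}

In particular, two complete Hitchin spaces are isometric as soon as a symplectic biholomorphism between them matches their K\"ahler classes.

We deduce this from Theorem~\ref{thm:unique}, a statement about algebraic Lagrangian fibrations. A compatible metric is small transverse to the fibers exactly where it is large along them. This reciprocity makes the Aubin energy between two compatible metrics, computed fiber by fiber, a plurisubharmonic function on the base. Completeness gives a logarithmic bound for this function, and a growth condition on one of the two metrics then forces it to vanish. For the Hitchin metric, the growth condition follows from an interior estimate for the Higgs field. We need no description of the metric at infinity.

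It remains to find the image of the period map. Consider integers $d'$, $0<s<r$ and $0\leq s_i^{(k)}\leq m_i^{(k)}$ with $\sum_ks_i^{(k)}=s$ for each $i$ and $\sum_{i,k}s_i^{(k)}\sigma_i^{(k)}=0$. Each such \emph{type} defines a \emph{wall} $\{d'+\sum s_i^{(k)}\alpha_i^{(k)}=0\}$. A weight in $\cW_\sigma$ is \emph{generic} if it lies on no wall, and a \emph{chamber} is a connected component of the set of generic weights. By \emph{type $D_4$} we mean $g=0$ and $r=2$, with full flags at four points.

\begin{quoted}{Theorem~\ref{thm:cone}}
Suppose that $g\geq2$ or that the data have type $D_4$, and let $\alpha$ lie in a chamber $\cC$. The K\"ahler classes of $\cM(\alpha,\sigma)$ are exactly the classes $4\pi^2t\,\kappa(\alpha')$ with $t>0$ and $\alpha'\in\cC$. Each contains a complete compatible form, unique up to the flows $e^X$. The resulting hyperk\"ahler manifold is $\cM(\alpha',\sigma/t)$ with its Hitchin metric multiplied by $t$.
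\end{quoted}

For example, take one marked point with the trivial flag and $\gcd(r,d)=1$. This is the usual moduli space of Higgs bundles on $C$, and $\cC$ is a point. For $g\geq2$, the complete hyperk\"ahler metrics compatible with its symplectic form are thus, up to the flows $e^X$, a single one-parameter family. In type $D_4$, the theorem implies that every ALG gravitational instanton of cone angle $\pi$ is a Hitchin moduli space (Corollary~\ref{cor:D4}). We do not determine the K\"ahler cone in the remaining cases of genus zero or one.

\subsection{Relation to Other Work}

Much of the work on these periods is directed at Boalch's modularity conjecture, that every ALG or ALG$^*$ gravitational instanton is a Hitchin moduli space. An open dense set of periods was realized in type $D_4$ by Fredrickson, Mazzeo, Swoboda and Weiss \cite{FMSW26}, and in types $E_6,E_7,E_8$ in \cite{DFY26}. Cao then proved the conjecture for $E_6,E_7,E_8$, allowing weights to collide as we do \cite{Cao26a}, and for the seven wild types \cite{Cao26b}. His proofs combine asymptotic estimates with the Torelli theorem of Chen, Viaclovsky and Zhang \cite{CVZ24}. These results concern real dimension four. Type $D_4$ is the one case that Cao's theorems do not cover.

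Uniqueness under asymptotic hypotheses is known on rational elliptic surfaces by Chen--Chen \cite{CC21} and Collins--Jacob--Lin \cite{CJL20}. In dimension four, Ozuch's finite energy theorem \cite{Ozu26} gives a route from completeness to such asymptotics. In higher dimensions, Kotani \cite{Kot26} has a Torelli theorem for algebraic hyperk\"ahler metrics asymptotic to a cone. We know of no earlier uniqueness theorem for Hitchin metrics in dimension greater than four.

Several of our tools are borrowed. The period calculation follows the Chern--Weil method of Atiyah and Bott \cite{AB83}. For parabolic bundles without Higgs field see \cite{BR93}; transgression over closed parameter surfaces is used for rank-two Higgs bundles in \cite{Cao26b}. Correcting the $\partial\bar\partial$-lemma by a fiberwise translation is an idea of Hein \cite{Hei12}. Our use of the Alexandrov--Bakelman--Pucci argument follows B{\l}ocki \cite{Blo05} and Sz\'ekelyhidi \cite{Sze18}. The main new steps are Proposition~\ref{prop:log} and Lemma~\ref{lem:positive}.

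\subsection{Conventions and Standard Results}

We write $I$ for the complex structure, $dd^c=2\I\partial\bar\partial$, and $\euc$ for a Euclidean K\"ahler form. The notation $a\lesssim b$ means that $a$ is at most a constant times $b$. We use the following results.

\begin{enumerate}
\item[(S1)] A continuous semialgebraic function on a closed semialgebraic subset of $\R^m$ grows at most polynomially \cite[\S2.6]{BCR98}.
\item[(S2)] If $v$ is plurisubharmonic on the unit ball of $\C^n$, with $v(0)=0$ and $v<1$, then $\int_{|w|<1/2}e^{-v}$ is bounded in terms of $n$ \cite[\S4.4]{Hor90}.
\item[(S3)] On a complete manifold with nonnegative Ricci curvature, each ball $B(x,t)$ carries a smooth compactly supported function $0\leq\chi\leq1$ with $\chi(x)=1$ and $|\Delta\chi|\lesssim t^{-2}$. The constant depends only on the dimension \cite[Theorem~6.33]{CC96}.
\item[(S4)] Where the real Hessian of a function $v$ on $\C^m$ is nonnegative, we have $\det D^2v\lesssim(\det v_{j\bar k})^2$ \cite{Blo05}.
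\item[(S5)] Let $f$ be a proper surjection from a holomorphic symplectic K\"ahler manifold onto a normal variety, with Lagrangian general fiber. Then $R^1f_*\mathcal O$ is torsion free (Koll\'ar, Saito) and $f$ is equidimensional (Matsushita); see \cite[Theorem~2 and Corollary~1]{Mat00}.
\end{enumerate}

\section{A Uniqueness Theorem for Lagrangian Fibrations}\label{sec:unique}

This section makes no reference to Higgs bundles. Let $M$ be a smooth connected quasi-projective variety of dimension $2n>0$ with an algebraic symplectic form $\Omega$. Let $f\colon M\to\C^n$ be a proper surjective morphism whose general fiber is Lagrangian, possibly disconnected. Put $\rho=(1+|f|^2)^{1/2}$. A holomorphic vector field is \emph{vertical} if it annihilates $f$; its flow then exists for all time.

\begin{theorem}\label{thm:unique}
Let $\omega$ be a compatible K\"ahler form on $M$ such that, for some $0<\eps\leq1$,
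\begin{equation}\label{eq:growth}
 |df|_\omega\lesssim\rho^{1-\eps}.
\end{equation}
If $\omega'$ is a complete compatible K\"ahler form with $[\omega']=[\omega]$ in $H^2(M,\R)$, then $\omega'=(e^X)^*\omega$ for a vertical vector field $X$ preserving $\Omega$.
\end{theorem}

Note that $\omega$ is itself complete, since $\log\rho$ is proper with bounded gradient.

Choose a nonzero polynomial $\delta$ such that $f$ is smooth over $B^\circ=\{\delta\neq0\}$, and let $M^\circ=f^{-1}(B^\circ)$. Scale $\delta$ and choose $N_0$ so that
\[
 R=\rho^{N_0}/|\delta|\geq2\rho .
\]
We regard $\rho$ and $R$ as functions on either the base or the total space. Throughout this section, $N$ is a large constant that may increase from line to line and depends only on $(M,\Omega,f,\omega)$ and these choices.

Define $X_j$ by $\iota_{X_j}\Omega=df_j$. These fields commute and frame the fibers over $B^\circ$. Each connected component $F$ of such a fiber is therefore an abelian variety, and we call it a \emph{torus}. Let $\mu$ be its Haar probability measure and $\omega_F$ the flat K\"ahler form in the class $[\omega|_F]$. Any K\"ahler form $\vartheta$ in this class averages to $\omega_F$ under translations, so
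\begin{equation}\label{eq:average}
 |X|^2_{\omega_F}=\int_F|X|^2_\vartheta\,d\mu\qquad\text{for }X=\textstyle\sum w_jX_j,\ w\in\C^n.
\end{equation}

\subsection{Fiberwise Translations}

We first pass from equality of de Rham classes to the existence of a potential.

\begin{lemma}\label{lem:translate}
Let $U$ be $\C^n$ or a ball in $B^\circ$, and let $M_U$ be a component of $f^{-1}(U)$. Let $\vartheta,\vartheta'$ be cohomologous closed real $(1,1)$-forms on $M_U$ that are positive on the tori. Then
\[
 \vartheta'=(e^X)^*\vartheta+dd^c\phi
\]
for a vertical field $X$ and a smooth real function $\phi$. If $\vartheta$ and $\vartheta'$ are compatible K\"ahler forms, then $X$ preserves $\Omega$.
\end{lemma}

\begin{proof}
Write $\vartheta'-\vartheta=da$ with $a$ real, so that $\bar\partial a^{0,1}=0$. On a torus $F$, contraction with $\vartheta$ is an isomorphism $H^0(F,T_F)\to H^1(F,\mathcal O)$. Define $X$ on each torus by $[\iota_X\vartheta]=[a^{0,1}]$.

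Let $\tilde f\colon M_U\to\tilde U$ be the Stein factorization. For a $(1,0)$-vector $v$ at $\tilde f(F)$, the form $\iota_v\Omega|_F$ is holomorphic and independent of the lift of $v$. Moreover
\[
 \int_Fa^{0,1}\wedge\iota_v\Omega\wedge\vartheta^{n-1}
 =\int_F\iota_X\vartheta\wedge\iota_v\Omega\wedge\vartheta^{n-1}
 =\pm\frac1n\,\Omega(X,v)\int_F\vartheta^n.
\]
Hence $\iota_X\Omega=\tilde f^*\xi$, where $\xi$ is a constant multiple of $\tilde f_*(a^{0,1}\wedge\Omega\wedge\vartheta^{n-1})$. This pushforward is a $\bar\partial$-closed $(1,0)$-current on the whole smooth locus of $\tilde U$, so it is holomorphic there. By normality of $\tilde U$ and (S5), $X$ is holomorphic outside a subset of codimension two. It therefore extends to $M_U$.

We have $(e^X)^*\vartheta-\vartheta=da_1$ for a real form $a_1$ with $a_1^{0,1}=\int_0^1(e^{tX})^*\iota_X\vartheta\,dt$. Translations act trivially on $H^1(F,\mathcal O)$. So the section of $R^1f_*\mathcal O$ defined by $(a-a_1)^{0,1}$ vanishes over $B^\circ$, and hence everywhere by (S5). Since $U$ is Stein, $(a-a_1)^{0,1}$ is $\bar\partial$-exact. This gives $\phi$.

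Suppose now that both forms are compatible. Let $J$ be the second complex structure of $\vartheta$. The orthogonal complement of $TF$ is $J(TF)$, which is Lagrangian. Evaluating on lifts to this complement shows that the two-form $\tilde f_*(\vartheta^n\wedge\Omega)$ vanishes over $B^\circ$. The same holds for $\vartheta'$. Since $(e^X)^*\Omega=\Omega+\tilde f^*d\xi$,
\[
 0=\tilde f_*(e^X)^*(\vartheta^n\wedge\Omega)
  =\tilde f_*\bigl((\vartheta'-dd^c\phi)^n\wedge\Omega\bigr)+\Bigl(\int_F\vartheta^n\Bigr)d\xi .
\]
The form $(\vartheta'-dd^c\phi)^n\wedge\Omega$ differs from $\vartheta'^n\wedge\Omega$ by $dd^c$ of an $(n+1,n-1)$-form, whose fiber integral is zero by type. Thus $d\xi=0$.
\end{proof}

\subsection{Estimates on the Tori}

We next control how the tori degenerate, both at infinity and along $\{\delta=0\}$.

\begin{lemma}\label{lem:tori}
In the metric $\omega_F$, every torus satisfies
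\[
 R^{-N}|w|\leq\Bigl|\sum w_jX_j\Bigr|\leq R^N|w|,\qquad
 (\diam F)^2\leq N\log R,\qquad \inj F\geq R^{-N}.
\]
\end{lemma}

\begin{proof}
Let $\omega^0$ be the Fubini--Study form of a projective embedding of $M$, with flat representatives $\omega^0_F$. The volume of $\omega_F$ and its eigenvalues relative to $\omega_F^0$ are determined by intersection numbers, so they do not depend on $F$. It is enough to treat $\omega_F^0$.

The maximum of $|\sum w_jX_j|_{\omega^0}^{\pm1}$ over $|w|=1$ and over $f^{-1}(u)$ is a continuous semialgebraic function on $B^\circ\cong\{(u,u'):u'\delta(u)=1\}$. The first estimate follows from (S1) and \eqref{eq:average}.

The tori are polarized by $\omega^0$ and parametrized by a finite \'etale cover of $B^\circ$. Pass to a further cover that has a normal crossing compactification with unipotent local monodromy. Near a boundary point with local equation $t_1\cdots t_k=0$, the nilpotent orbit theorem \cite{Sch73} gives a period matrix of the form $\tau=\sum_jS_j\log t_j/2\pi\I+\tau_0(t)$. Here the $S_j$ are real and semipositive, $\tau_0$ is holomorphic, and $\Im\tau\gtrsim1$. The lattice thus has a basis of squared lengths $\lesssim\sum_j\bigl|\log|t_j|\bigr|$. Since $|t_j|\geq R^{-N}$ by (S1), the diameter bound follows. The last bound holds because a flat torus has volume $\lesssim(\inj F)(\diam F)^{2n-1}$.
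\end{proof}

In the next lemma it is important that the exponent $c$ does not degenerate with $F$.

\begin{lemma}\label{lem:skoda}
There is $c>0$ such that every smooth function $\psi$ on a torus $F$ with $\omega_F+dd^c\psi\geq0$ and $\int_F\psi\,d\mu=0$ satisfies
\[
 \sup\psi\leq N\log R,\qquad \int_Fe^{-c\psi}\,d\mu\leq R^N.
\]
If also $\omega_F+dd^c\psi\leq\Lambda\omega_F$ with $\Lambda\geq1$, then $\inf\psi\geq-N\log(\Lambda R)$.
\end{lemma}

\begin{proof}
Pull back by an isogeny of fixed degree and divide $\psi$ by a fixed constant. For the first two estimates we may then assume that $F=\C^n/(\Z^n+\tau\Z^n)$ and that $\psi+Q$ is plurisubharmonic, where
\[
 w=x+\I y,\qquad Y=\Im\tau,\qquad Q(y)=\tfrac12y^TY^{-1}y .
\]
By Siegel reduction we may take $Y=V^T\operatorname{diag}(d_j)V$, with $V$ upper triangular, unipotent and bounded, and with $1\lesssim d_1\lesssim\cdots\lesssim d_n$. Then $Y^{-1}\lesssim1$ and $Y_{jj}\lesssim d_j$. Projecting $F$ to $(Y^{-1}y)_n\in\R/\Z$ shows that $d_n\lesssim(\diam F)^2$. Hence $\tr Y\leq N\log R$.

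Let $\psi^+(y)=\max_x\psi(x+\I y)$. This function is $Y\Z^n$-periodic, and $Q+\psi^+$ is convex. Let $Y^{-1}y+q$ be a subgradient of $Q+\psi^+$ at $y$. Comparing the values at $y$ and at $y\pm Ye_j$ gives
\[
 |(Yq)_j|\leq\tfrac12Y_{jj}\lesssim d_j .
\]
Since $(V^T)^{-1}$ is bounded and lower triangular, it follows that $d_j|(Vq)_j|\lesssim d_j$. So $|q|\lesssim1$. Thus $\psi^+$ is uniformly Lipschitz, and by periodicity $\psi^+\geq\sup\psi-N\log R$.

Given $y_0$, choose $w_0=x_0+\I y_0$ with $\psi(w_0)=\psi^+(y_0)$. The function $\psi(w)-\psi^+(y_0)+Q(y-y_0)$ is plurisubharmonic, vanishes at $w_0$, and is uniformly bounded above on $|w-w_0|\leq2\sqrt n$. By (S2) there is a uniform $c>0$ such that the integral of $e^{-c(\psi-\psi^+(y_0))}$ over the unit cube centered at $w_0$ is uniformly bounded. This cube contains a full period in $x$. Averaging over $y_0\in\R^n/Y\Z^n$ gives
\[
 \int_Fe^{-c(\psi-\sup\psi)}\,d\mu\leq R^N .
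\]
The first estimate follows by Jensen's inequality, and the second from $\sup\psi\geq0$.

For the last estimate, we have $\Delta\psi\lesssim\Lambda$. The mean of $\psi$ over the flat ball of radius $\min(\Lambda^{-1/2},\inj F)$ about a point $p$ is therefore at most $\psi(p)+N$. This ball has Haar measure at least $(\Lambda R)^{-N}$. Jensen's inequality on the ball gives $e^{-c\psi(p)}\leq(\Lambda R)^N$.
\end{proof}

\subsection{A Logarithmic Bound from Completeness}

Let $\omega'$ be a compatible form in the class $[\omega]$. Define a function $\psi$ on $M^\circ$, torus by torus, by
\[
 \omega'|_F=\omega_F+dd^c(\psi|_F),\qquad\int_F\psi\,d\mu=0 .
\]
We will bound $\psi$ by using $\hat\omega=\omega'-dd^c\psi$ as a background metric.

\begin{lemma}\label{lem:chart}
The function $\psi$ is smooth, and $\hat\omega\gtrsim\rho^{2\eps-2}f^*\euc$. Let $x_1\in M^\circ$ and $R_1=R(x_1)$. There are holomorphic coordinates $\zeta=(f-f(x_1),w)$ on a ball $|\zeta|\leq R_1^{-N}$ centered at $x_1$ in which
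\[
 \partial/\partial w_j=X_j,\qquad R_1/2\leq R\leq2R_1,\qquad \hat\omega\geq R_1^{-N}\euc,
\]
and $\omega'^{2n}$ is a fixed constant multiple of $\euc^{2n}$.
\end{lemma}

\begin{proof}
Let $U$ be the ball of radius $R_1^{-N}$ about $u_1=f(x_1)$. For large $N$ we have $R_1/2\leq R\leq2R_1$ on $U$. Let $M_U$ be the component containing $x_1$. It has a holomorphic section, because $U$ is Stein and contractible. The flows of the $X_j$ then identify $M_U$ with the quotient of $U\times\C^n$ by a lattice with holomorphic basis $\ell_1(u),\dots,\ell_{2n}(u)$. In these coordinates $\Omega-\sum dw_j\wedge du_j$ is pulled back from $U$, which gives the claim about $\omega'^{2n}$.

Introduce real coordinates $t_k$ by $w=\sum t_k\ell_k(u)$. Let $\omega_B$ be the two-form with constant coefficients in the $dt_k$ that restricts to $\omega_F$ on every torus. It is closed and cohomologous to $\omega'$. It is obtained from $\omega_F$ by replacing $dw$ with
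\begin{equation}\label{eq:betti}
 \textstyle\sum_k\ell_k\,dt_k=dw-\sum_kt_k\,d\ell_k,
\end{equation}
so it is a semipositive $(1,1)$-form. By Lemma~\ref{lem:translate}, after changing the zero section we have $\omega'=\omega_B+dd^c\phi$. The level sets of $t$ are holomorphic sections $s_t$ on which $\omega_B$ vanishes. Translation by one of them preserves $\omega_B$, so we may assume that $x_1$ lies on the zero section.

Let $\bar\phi(u)=\int_{[0,1]^{2n}}\phi(s_t(u))\,dt$. Then $\psi=\phi-\bar\phi$ is smooth, and
\[
 \hat\omega=\omega_B+f^*\beta,\qquad\beta=dd^c\bar\phi=\int s_t^*\omega'\,dt .
\]
For $v\in T_uU$ we have $|v|\leq|df|_{\omega'}\,|ds_t(v)|_{\omega'}$. By Cauchy--Schwarz,
\[
 |v|^2\leq|v|_\beta^2\int_F|df|_{\omega'}^2\,d\mu .
\]
For a compatible form, $|df_j|$ is a universal multiple of $|X_j|$. By \eqref{eq:average}, the integral of $|df|^2=\sum|df_j|^2$ is unchanged when $\omega'$ is replaced by $\omega$. So \eqref{eq:growth} gives $\beta\gtrsim\rho^{2\eps-2}\euc$.

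Choose the basis so that the $\ell_k(u_1)$ have $\omega_F$-length $\lesssim\diam F$. The period map is distance decreasing for the Kobayashi metrics. Hence the flat metrics, written in the coordinates $t$, are uniformly equivalent over $\frac12U$. Lemma~\ref{lem:tori} gives $|\ell_k|\leq R_1^N$ on $\frac12U$, and Cauchy's estimate gives $|d\ell_k|\leq R_1^N$ on $\frac14U$. The tori have fixed volume, so by Cramer's rule $|t_k|<\frac12$ on a ball $|\zeta|\leq R_1^{-N}$. This ball embeds in $M$. On it, \eqref{eq:betti}, Lemma~\ref{lem:tori} and the lower bound for $\beta$ give $\euc\leq R_1^N\hat\omega$.
\end{proof}

\begin{proposition}\label{prop:log}
If $\omega'$ is complete, then $|\psi|\lesssim\log R$ on $M^\circ$, with a constant that may depend on $\omega'$.
\end{proposition}

\begin{proof}
The upper bound is in Lemma~\ref{lem:skoda}. We show that $\Psi=\psi+L\log R$ is bounded below when $L$ is large. The constants $N$ will not depend on $L$.

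On a set $\{\rho\leq\rho_1\}$ the fields $X_j$ have bounded $\omega'$-length. Lemmas~\ref{lem:tori} and~\ref{lem:skoda} give $\psi\geq-N\log R-\mathrm{const}(\rho_1)$ there. For $L>N$, the function $\Psi$ is thus bounded below on compact subsets of $M$ and tends to $+\infty$ along $M\smallsetminus M^\circ$. Also $dd^c\log R\lesssim\rho^{-2}f^*\euc$ on $M^\circ$. By Lemma~\ref{lem:chart} there is $\rho_0$, depending on $L$, such that
\begin{equation}\label{eq:barrier}
 L\,dd^c\log R\leq\tfrac12\hat\omega\qquad\text{where }\rho\geq\rho_0 .
\end{equation}

Suppose $\inf\Psi=-\infty$. There are points $x_0$, with $s=-\Psi(x_0)$ arbitrarily large, such that $\Psi\geq-2s$ on the $\omega'$-ball $B(x_0,1/s)$. Indeed, if a point fails this test, move to a point of its ball where $\Psi<-2s$, and repeat. The steps have summable lengths, so by completeness the points stay in a compact set, and the process stops.

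The metric $\omega'$ is Ricci flat. Take $\chi$ as in (S3) for this ball. Define
\[
 \tilde\Psi=\min\{\Psi+3s(1-\chi),\,0\}\quad\text{on }B(x_0,1/s),\qquad\tilde\Psi=0\quad\text{elsewhere}.
\]
This function is continuous with compact support. Where it is negative, it is smooth and at least $\Psi$. It attains a minimum, of value at most $-s$, at some $x_1\in M^\circ$. For large $s$ we have $\rho(x_1)\geq\rho_0+1$.

Use the chart of Lemma~\ref{lem:chart} at $x_1$. Choose $\eta=R_1^{-N}$ so that the chart contains $|\zeta|\leq\eta$ and $\eta\,dd^c|\zeta|^2\leq\frac12\hat\omega$ there. Put
\[
 v=\tilde\Psi+\eta|\zeta|^2,\qquad
 \Gamma=\{\,|\zeta|<\eta:\ \tilde\Psi\leq1-s,\ D^2v\geq0\,\}.
\]
For a real covector $p$ with $|p|<\eta^2$, the function $v-p\cdot\zeta$ is larger on $|\zeta|=\eta$ than at $0$. Its minimum is attained at a point of $\Gamma$, where $dv=p$. The area formula gives
\begin{equation}\label{eq:abp}
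 \eta^{8n}\lesssim\int_\Gamma\det D^2v .
\end{equation}
On $\Gamma$, the identity $dd^c\psi=\omega'-\hat\omega$ and \eqref{eq:barrier} give
\[
 0\leq dd^cv\leq\omega'-3s\,dd^c\chi .
\]
The $\omega'$-trace of the right side is $\lesssim s^3$, so $(dd^cv)^{2n}\lesssim s^{6n}\omega'^{2n}$. By (S4), $\det D^2v\lesssim s^{12n}$. Thus \eqref{eq:abp} bounds the Lebesgue measure of $\Gamma$ from below:
\[
 |\Gamma|\geq R_1^{-N}s^{-12n}.
\]

On the other hand, $\psi\leq1-s-L\log(R_1/2)$ on $\Gamma$. By Lemma~\ref{lem:tori}, Lebesgue measure in $w$ is at most $R^N\mu$. Applying Lemma~\ref{lem:skoda} on each torus gives
\[
 |\Gamma|\leq R_1^N\,e^{c(1-s)}(R_1/2)^{-cL}.
\]
Fix $L>N$ with $cL\geq2N$. The two bounds imply $e^{c(s-1)}\leq2^{cL}s^{12n}$, which is false for large $s$.
\end{proof}

\subsection{The Fiberwise Energy}

Let $\omega$ and $\omega'$ be cohomologous compatible forms. Write $\langle\cdot,\cdot\rangle$ and $J$ for the metric and second complex structure of $\omega$, and $\langle G\cdot,\cdot\rangle$ for the metric of $\omega'$. The two structures share $\Re\Omega$, so the second complex structure of $\omega'$ is $G^{-1}J$. Its square is $-1$, whence $J^{-1}GJ=G^{-1}$. The endomorphism
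\[
 P=G+G^{-1}-2
\]
is nonnegative, commutes with $I$ and $J$, and vanishes only where $\omega'=\omega$.

\begin{lemma}\label{lem:positive}
Let $v$ be a real tangent vector at $u\in B^\circ$, and let $\tilde v$ be its lift $\omega$-orthogonal to the fiber. Then
\[
 f_*\bigl((\omega'-\omega)\wedge\omega^n\bigr)(v,Iv)=\int_{f^{-1}(u)}\langle P\tilde v,\tilde v\rangle\,\omega^n .
\]
\end{lemma}

\begin{proof}
Put $q(e)=\langle(G-1)e,e\rangle$. At a point of a torus $F$, choose a unitary basis $e_1,\dots,e_n$ of $TF$ with $J\tilde v=|\tilde v|e_1$. The integrand on the left side is
\[
 \Bigl(q(\tilde v)+q(J\tilde v)+|\tilde v|^2\sum_{k\geq2}q(e_k)\Bigr)\omega^n .
\]
The first two terms add up to $\langle P\tilde v,\tilde v\rangle$, since $J^{-1}GJ=G^{-1}$. If $n=1$ we are done. Otherwise consider $\nu=\iota_{\tilde v}\Omega|_F$. This is a holomorphic one-form on $F$, hence closed. It vanishes on $e_2,\dots,e_n$, and $|\nu(e_1)|=|\tilde v|$. The last term is therefore a universal multiple of
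\[
 \I\,\nu\wedge\bar\nu\wedge(\omega'-\omega)\wedge\omega^{n-2},
\]
which is exact on $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
By Lemma~\ref{lem:translate}, after pulling back $\omega'$ by a vertical symplectic flow we have $\omega'=\omega+dd^c\phi$ on $M$. We must show that $P=0$. Proposition~\ref{prop:log}, applied to both forms, shows that the oscillation of $\phi$ on each torus is $\lesssim\log R$. On $B^\circ$ define
\[
 \cI(u)=\int_{f^{-1}(u)}\phi\,(\omega^n-\omega'^n),\qquad
 e(u)=\int_{f^{-1}(u)}\tr P\ \omega^n .
\]
Integration by parts gives $\cI=\sum_k\int d\phi\wedge d^c\phi\wedge\omega^k\wedge\omega'^{n-1-k}\geq0$. Moreover,
\[
 dd^c\cI=f_*\bigl((\omega'-\omega)\wedge\omega^n\bigr)+f_*\bigl((\omega-\omega')\wedge\omega'^n\bigr).
\]
Both terms are nonnegative by Lemma~\ref{lem:positive}, with the roles of the forms exchanged in the second. Since $P$ commutes with $J$, its trace over $(TF)^\perp=J(TF)$ is $\frac12\tr P$. Summing the first term over an orthonormal basis of $\C^n$ and using \eqref{eq:growth}, we obtain
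\begin{equation}\label{eq:lower}
 \Delta\cI\gtrsim\rho^{2\eps-2}e .
\end{equation}
The function $\cI$ is bounded on bounded sets, because $\phi$ is continuous on $M$. So it extends to a subharmonic function on $\C^n$.

Let $a\leq1$ be the least eigenvalue of $G$. On a torus, $\omega^n-\omega'^n$ has integral zero and is at most $(1-a^n)\omega^n$. Also $1-a^n\leq n(1-a)\leq n(\tr P)^{1/2}$. Subtracting from $\phi$ its minimum on each torus, we get
\begin{equation}\label{eq:upper}
 \cI\lesssim\log R\cdot\min(1,e^{1/2}).
\end{equation}

Write $\avg_t$ for the mean over $\{|u|\leq t\}$, where $t\geq2$. The polynomials $t^{-\deg\delta}\delta(tu)$ stay in a compact set of nonzero polynomials, so $\avg_t(\log R)^2\lesssim(\log t)^2$. Hence $\avg_{2t}\cI\lesssim\log t$. Testing the positive measure $\Delta\cI$ against a cutoff function at scale $t$ and using \eqref{eq:lower} gives $\avg_te\lesssim t^{-2\eps}\log t$. By \eqref{eq:upper} and Cauchy--Schwarz,
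\[
 \avg_t\cI\lesssim t^{-\eps}(\log t)^{3/2}\longrightarrow0 .
\]
The mean value inequality now forces $\cI=0$. Then \eqref{eq:lower} gives $e=0$, so $P=0$.
\end{proof}

\section{The Period Formula}\label{sec:periods}

We return to Higgs bundles. After recalling the facts we need about the moduli spaces, we compute the periods by comparing two connections on the universal bundle.

\subsection{The Moduli Spaces}\label{sec:moduli}

Let $z$ be a coordinate at $p_i$ and $\theta=\arg z$. Near $p_i$, a Higgs bundle splits holomorphically according to the distinct eigenvalues of its residue. Giving the flag is equivalent to giving a flag in each summand. By \eqref{eq:order}, each summand with its weights is an ordinary parabolic bundle. Their sum defines a filtered Higgs bundle in the sense of \cite{Sim90}, with semisimple graded residues and with the same stability condition.

Two operations leave this filtered object unchanged. We may reorder blocks with different residues. We may also make a Hecke modification in one summand, which adds $1$ to its smallest weight and lowers $d$ accordingly. We call these operations and their inverses \emph{relabelings}.

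In unitary terms a Higgs bundle is a pair $(A,\Phi)$ on $C^\circ=C\smallsetminus D$, with $\Phi=\varphi^\dagger-\varphi$. The model at $p_i$ is
\[
 A=\I\alpha_i\,d\theta,\qquad\Phi=-2\I\bigl(\Re\sigma_i\,d\theta+\Im\sigma_i\,d\log|z|\bigr),
\]
where $\alpha_i$ and $\sigma_i$ are block scalar matrices. Hitchin's equations say that $\nabla=d_A+\I\Phi$ and $d_A+\I\star\Phi$ are flat. In the normalization of \cite{DFY26},
\begin{equation}\label{eq:forms}
 (\omega_1-\I\omega_2)(\dot\nabla,\dot\nabla')=-\int_{C^\circ}\tr(\dot\nabla\wedge\dot\nabla'),
\end{equation}
and $\omega_1-\I\omega_3$ is given by the same formula with $\star\Phi$ in place of $\Phi$. We use the following standard facts.

\begin{enumerate}
\item[(H1)] The hyperk\"ahler manifold is the quotient, by a Banach gauge group, of the irreducible solutions with fixed determinant that differ from the model by elements of a weighted Sobolev space contained in $L^2$. Gauge transformations $\gamma$ are continuous on $C$ and block diagonal at $D$, with $d_A\gamma$ and $[\Phi,\gamma]$ in $L^2$. The quotient map is a smooth principal bundle for the group modulo scalars. Its local sections may be taken smooth on $C^\circ$. See \cite{Biq97} and \cite[\S\S2--5]{BB04}.
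\item[(H2)] Harmonic metrics identify this quotient with $\cM(\alpha,\sigma)$, and $\Omega$ with the algebraic form given by Serre duality. The harmonic metric differs from a model metric $\bigoplus_k|z|^{2\alpha_i^{(k)}}$ by an element of the complexified gauge group, smoothly in families. In particular, the two descriptions give the same classes $\Theta$ and $\lambda_i^{(k)}$. See \cite[\S\S6--7]{BB04} and \cite[\S4.3]{DFY26}.
\item[(H3)] If semistability equals stability, then $\cM(\alpha,\sigma)$ is smooth and quasi-projective, and the Hitchin map $h=(\tr\varphi^2,\dots,\tr\varphi^r)$ is proper. Indeed, after a small change to rational weights it is a closed subvariety of a moduli space of \cite{Yok93}.
\end{enumerate}

\subsection{Transgression at the Punctures}

Let $\Sigma$ be a closed oriented surface mapping to $\cM(\alpha,\sigma)$. Since $H^3(\Sigma,\Z)=0$, the projective universal bundle lifts to a vector bundle $\E$ on $\Sigma\times C$ whose transition functions are scalar multiples of gauge transformations. Let $\E_i^{(k)}\to\Sigma$ be its graded pieces at $p_i$, and let $e$ be its degree along $\Sigma$. We have $c_2(\End\E)=c_1(\E)^2-2r\ch_2(\E)$ and $\int c_1(\E)^2=2de$. By \eqref{eq:degree} and the trace condition on $\sigma$, the terms involving $e$ cancel, and
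\begin{equation}\label{eq:evaluate}
\begin{aligned}
 \langle\kappa(\alpha),[\Sigma]\rangle&=-\int_{\Sigma\times C}\ch_2(\E)-\sum_{i,k}\alpha_i^{(k)}\deg\E_i^{(k)},\\
 \sum_{i,k}\sigma_i^{(k)}\langle\lambda_i^{(k)},[\Sigma]\rangle&=\sum_{i,k}\sigma_i^{(k)}\deg\E_i^{(k)} .
\end{aligned}
\end{equation}

\begin{theorem}\label{thm:periods}
For all $\sigma$ and all $\alpha\in\cW_\sigma$,
\[
 [\omega_1]=4\pi^2\kappa(\alpha),\qquad [\Omega]=-8\pi^2\sum_{i,k}\sigma_i^{(k)}\lambda_i^{(k)}.
\]
\end{theorem}

\begin{proof}
It suffices to evaluate both sides on a smooth map from $\Sigma$. Choose local sections as in (H1) over an open cover of $\Sigma$. Let $\gamma_{ab}(t,z)$ be the transition functions of $\E$, and let $\chi_b$ be a subordinate partition of unity. Near $p_i$, the matrices
\[
 \gamma_a(t,z)=\sum_b\chi_b(t)\,\gamma_{ab}(t,z)\,\gamma_{ab}(t,p_i)^{-1}
\]
are invertible. They define an isomorphism from the pullback of $\bigoplus_k\E_i^{(k)}$ to $\E$, which we use to make $\E$ a smooth bundle across $\Sigma\times D$. The matrices $\gamma_a^{\pm1}$ and their $t$-derivatives are bounded and have $\nabla$-derivatives in $L^2$.

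Choose a smooth connection $\mathbf D_0$ on $\E$ which, near each $p_i$, is pulled back from a block diagonal connection on $\bigoplus_k\E_i^{(k)}$. Let $\mathbf D$ be the connection on $\Sigma\times C^\circ$ that equals $\mathbf D_0$ along $\Sigma$ and equals the flat connection $\nabla$ along $C^\circ$. Denote the curvatures by $\mathbf F_0$ and $\mathbf F$.

In a chart of $\Sigma$, write $\mathbf D=\nabla+\sum_j(\partial_j+\xi_j)\,dt_j$. Flatness of $\nabla$ gives
\[
 \tfrac12\tr\mathbf F^2=-dt_1\wedge dt_2\wedge\tr\bigl((\partial_1\nabla-\nabla\xi_1)\wedge(\partial_2\nabla-\nabla\xi_2)\bigr).
\]
The $\xi_j$ are bounded, and the forms $\partial_j\nabla$ and $\nabla\xi_j$ are $\nabla$-closed and in $L^2$. Integrate by parts using cutoff functions at $D$ whose gradients tend to zero in $L^2$. The terms containing $\xi_j$ drop out, so by \eqref{eq:forms}
\[
 \int_\Sigma(\omega_1-\I\omega_2)=\frac12\int_{\Sigma\times C^\circ}\tr\mathbf F^2 .
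\]

The difference $a=\mathbf D-\mathbf D_0$ has components only along $C$. On $\Sigma\times\{|z|=\eps\}$ it is a multiple of $d\theta$, so the Chern--Simons form there reduces to $2\tr(a\wedge\mathbf F_0)$. Near $p_i$,
\[
 a=\I(\alpha_i-2\I\Re\sigma_i)\,d\theta+2\Im\sigma_i\,d\log|z|+b,\qquad b\in L^2 .
\]
The integral of $|b|$ over $\Sigma\times\{|z|=\eps\}$ tends to zero along some sequence $\eps\to0$. The trace of the $k$th block of $\mathbf F_0$ integrates over $\Sigma$ to $-2\pi\I\deg\E_i^{(k)}$, and the boundary circle is oriented by $-d\theta$. Stokes' theorem gives
\[
 \int_\Sigma(\omega_1-\I\omega_2)
 =-4\pi^2\int_{\Sigma\times C}\ch_2(\E)-4\pi^2\sum_{i,k}\bigl(\alpha_i^{(k)}-2\I\Re\sigma_i^{(k)}\bigr)\deg\E_i^{(k)} .
\]
By \eqref{eq:evaluate}, this is the assertion for $\omega_1$ and $\omega_2$. Replacing $\Phi$ by $\star\Phi$ replaces $\Re\sigma$ by $\Im\sigma$, and gives the assertion for $\omega_3$.
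\end{proof}

\begin{remark}
The same calculation applies to the irregular moduli spaces of \cite{BB04}. The higher polar terms of the model are exact, so they contribute nothing to the boundary integral.
\end{remark}

\section{The Torelli Theorem}\label{sec:torelli}

We now verify the hypotheses of Theorem~\ref{thm:unique} for the Hitchin metric. Assume that semistability equals stability, and let $M$ be a component of $\cM(\alpha,\sigma)$ of dimension $2n>0$. Complete integrability goes back to Hitchin \cite{Hit87}. The period formula gives a short proof that covers all our data and uses no spectral curves.

\begin{lemma}\label{lem:lagrangian}
The general fiber of $h\colon M\to h(M)$ is Lagrangian, and the classes $\lambda_i^{(k)}$ restrict to zero on it.
\end{lemma}

\begin{proof}
Choose linear coordinates $h_j$ on the summands of the target of $h$. Each has the form
\begin{equation}\label{eq:hamiltonians}
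 h_j=\int_Cb_j\tr\varphi^{d_j},
\end{equation}
where $b_j$ is a smooth tensor with compact support in a fixed disk in $C^\circ$. Its Hamiltonian flow fixes $\varphi$ and the flags, and adds to $\bar\partial_E$ a multiple of the trace-free part of $b_j\varphi^{d_j-1}$. So the $h_j$ Poisson commute, and a component $F$ of the general fiber is coisotropic.

The class $r\lambda_i^{(k)}$ is the first Chern class of the holomorphic line bundle with fibers
\[
 (\det\gr F_i^{(k)})^{r}\otimes(\det E_{p_i})^{-m_i^{(k)}}.
\]
By Theorem~\ref{thm:periods}, $[\Omega|_F]$ has type $(1,1)$ on the projective manifold $F$. It also has type $(2,0)$, so $\Omega|_F=0$.

Thus $F$ is Lagrangian, and it is an abelian variety whose translations are generated by the Hamiltonian flows. These flows commute with complex gauge transformations and change nothing near $D$, so they lift to the line bundles above. A translation invariant line bundle on an abelian variety has zero first Chern class.
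\end{proof}

\begin{lemma}\label{lem:growth}
There is a finite surjective morphism $p\colon h(M)\to\C^n$ such that $f=p\circ h$ and $\omega_1$ satisfy \eqref{eq:growth}.
\end{lemma}

\begin{proof}
Let $\varrho=1+\sum_j|h_j|^{1/d_j}$. On a compact subset of $C^\circ$, the eigenvalues of $\varphi$ are $\lesssim\varrho$. Simpson's interior estimate says that if the eigenvalues of a harmonic bundle on a disk are bounded by $\Lambda$, then $|\varphi|\lesssim1+\Lambda$ on a smaller disk, with a constant depending only on the rank and the disks \cite[Proposition~2.1]{Moc16}. So $|\varphi|\lesssim\varrho$ on the supports of the $b_j$. Differentiate \eqref{eq:hamiltonians} along the harmonic representative of a tangent vector. Cauchy--Schwarz gives
\[
 |dh_j|_{\omega_1}\lesssim\varrho^{d_j-1}.
\]

By (H3) and Lemma~\ref{lem:lagrangian}, $Z=h(M)$ is a closed subvariety of dimension $n$. Give $h_j$ the weight $d_j$. Let $Z_\infty$ be the cone defined by the top weighted parts of the polynomials vanishing on $Z$; it also has dimension $n$. Choose weighted homogeneous polynomials $p_1,\dots,p_n$ of a common degree $m$ with no common zero on $Z_\infty\smallsetminus\{0\}$.

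Any divergent sequence in $Z$ subconverges, after weighted rescaling by $\varrho^{-1}$, to a point of $Z_\infty\smallsetminus\{0\}$. Hence $1+|p|$ is comparable to $\varrho^m$ on $Z$. In particular $p|_Z$ is proper, so it is finite and surjective. Finally, $|df|\lesssim\varrho^{m-1}\lesssim\rho^{1-1/m}$.
\end{proof}

\begin{theorem}\label{thm:torelli}
Suppose that every $\alpha$-semistable Higgs bundle is stable. If $\omega'$ is a complete compatible K\"ahler form on $(\cM(\alpha,\sigma),\Omega)$ with $[\omega']=[\omega_1]$, then $\omega'=(e^X)^*\omega_1$ for a holomorphic symplectic vector field $X$ tangent to the Hitchin fibers.
\end{theorem}

\begin{proof}
Work on one component. The general fiber of the map $f$ of Lemma~\ref{lem:growth} is a finite union of general fibers of $h$. It is Lagrangian by Lemma~\ref{lem:lagrangian}, and a vector field that annihilates $f$ also annihilates $h$. Apply Theorem~\ref{thm:unique}.
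\end{proof}

\section{The Image of the Period Map}\label{sec:image}

In this section either $g\geq2$ or the data have type $D_4$. Fix $\sigma$ and a chamber $\cC$, which is an open convex polyhedron in the affine space \eqref{eq:degree}. By the residue theorem, every invariant subbundle satisfies $\sum s_i^{(k)}\sigma_i^{(k)}=0$. So semistability equals stability on $\cC$, and the variety $\cM=\cM(\alpha,\sigma)$ is the same for all $\alpha\in\cC$. We show that each facet of $\cC$ is detected by a rational curve in $\cM$, and that the tautological classes span $H^2(\cM,\R)$.

\subsection{Rational Curves and Facets}

We need stable Higgs bundles of auxiliary types, with determinant and trace not yet fixed. Consider a type with parabolic degree zero and total residue zero. Simpson's correspondence \cite{Sim90} matches a block of weight $\alpha$ and residue $\sigma$ with a block of a filtered local system of weight $-2\Re\sigma$ and monodromy eigenvalue $\exp(-2\pi\I\alpha+4\pi\Im\sigma)$. It preserves stability and the nilpotent parts on the graded pieces. A stable Higgs bundle of the given type therefore exists whenever there is an irreducible local system with semisimple local monodromies having these eigenvalues. The product of all the eigenvalues is $1$.

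Such a local system exists in the three cases we need. In rank one this is clear. If $g\geq2$, choose an irreducible pair of matrices on the first handle. The surface group relation can then be solved on the second handle, since every matrix of determinant one is a commutator. In rank two and genus zero, with three nonscalar monodromies and general weights, take a twist of a hypergeometric local system.

\begin{lemma}\label{lem:curves}
For each facet of $\cC$ there is a nonconstant morphism $\CP^1\to\cM$ such that the affine function $\alpha'\mapsto\langle\kappa(\alpha'),[\CP^1]\rangle$ is positive on $\cC$ and vanishes on the facet.
\end{lemma}

\begin{proof}
Let $\alpha_0$ be a general point of the facet. Suppose first that $\alpha_0\in\cW_\sigma$, so that the facet lies on a wall. Choose $\alpha_0$-stable Higgs bundles $S'$ and $S''$ of the corresponding type and of the complementary type, named so that $\pardeg S'<0$ on $\cC$. Twist $S'$ by a line bundle of degree zero and add a holomorphic scalar form to its Higgs field, so that $S'\oplus S''$ has determinant $\mathcal L$ and trace zero.

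Extensions of $S''$ by $S'$ are classified by $\mathbb H^1$ of the complex
\[
 \ParHom(S'',S')\longrightarrow\SParHom(S'',S')\otimes K_C(D).
\]
Here $\ParHom$ denotes the maps preserving the flags, and $\SParHom$ those inducing zero on the graded pieces. In terms of the ranks and graded dimensions of $S'$ and $S''$, Riemann--Roch gives
\[
 \dim\mathbb H^1\geq(2g-2)s's''+\sum_i\Bigl(s's''-\sum_ks_i'^{(k)}s_i''^{(k)}\Bigr).
\]
The right side is at least $2$ when $g\geq2$, and equals $2$ in type $D_4$. A nonsplit extension is $\alpha_0$-semistable, and $S'$ is its only nonzero proper subobject of degree zero. It is therefore stable for $\alpha\in\cC$ near $\alpha_0$. A line in the projectivization of $\mathbb H^1$ gives a family
\[
 0\longrightarrow\mathcal O(1)\boxtimes S'\longrightarrow\E\longrightarrow\mathcal O\boxtimes S''\longrightarrow0 .
\]
By \eqref{eq:evaluate}, $\langle\kappa(\alpha'),[\CP^1]\rangle=-\pardeg_{\alpha'}S'$, as required.

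Otherwise exactly one inequality in \eqref{eq:order} becomes an equality at $\alpha_0$. Relabeling preserves the Hitchin metrics, so it preserves $\kappa$ by Theorem~\ref{thm:periods}. We may thus assume that the facet lies in $\alpha_i^{(k)}=\alpha_i^{(k+1)}$, where $\sigma_i^{(k)}=\sigma_i^{(k+1)}$. Merge these two blocks. Choose an $\alpha_0$-stable Higgs bundle of the merged type, and adjust its determinant and trace as before. Every refinement of its flag is stable for $\alpha\in\cC$ near $\alpha_0$. On a line in the Grassmannian of refinements, $\deg\E_i^{(k)}=-1$ and $\deg\E_i^{(k+1)}=1$. So \eqref{eq:evaluate} gives $\langle\kappa(\alpha'),[\CP^1]\rangle=\alpha_i'^{(k)}-\alpha_i'^{(k+1)}$.

In both cases the morphism is nonconstant, since $\kappa(\alpha)$ has nonzero degree on it.
\end{proof}

\subsection{The K\"ahler Cone}

\begin{lemma}\label{lem:span}
The space $\cM$ is connected, and the classes $\Theta$ and $\lambda_i^{(k)}$ span $H^2(\cM,\R)$.
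\end{lemma}

\begin{proof}
The span of these classes equals the span of $\kappa(\cC)$, so it is unaffected by relabeling. Take $\alpha\in\cC$ general. Then $\alpha$ is generic for every choice of residues. Indeed, a wall can fill the space \eqref{eq:degree} only if its type is proportional to that of $E$, and it would then be a wall for $\sigma$. Relabel so that \eqref{eq:order} holds for all $k<k'$. The family obtained by varying the residues is smoothly locally trivial by \cite[Theorem~5.1]{DFY26}, which holds in any degree as noted there. Our classes are defined on the total space, so we may assume $\sigma=0$.

In type $D_4$, the space is connected and $b_2=5$ \cite{BY96,FMSW26}. The class $\kappa$ depends only on the four gaps $\alpha_i^{(0)}-\alpha_i^{(1)}$, and in these coordinates the chamber is a bounded polytope in $\R^4$. The equations of its facets span the five-dimensional space of affine functions. By Lemma~\ref{lem:curves}, the values of $\kappa$ span a space of dimension five.

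For $g\geq2$ we use the proper Morse--Bott function $\|\varphi\|^2_{L^2}$; see \cite[\S3]{GGM07}. Its zero set is the moduli space $\mathcal N$ of stable parabolic bundles with determinant $\mathcal L$. At any other critical point, $E=E_0\oplus\cdots\oplus E_\ell$ with $\ell\geq1$ and $\varphi(E_j)\subset E_{j+1}\otimes K_C(D)$. The negative space of the Hessian contains $H^1(C,U)$, where $U=\ParHom(E_0,E_\ell)$. Stability gives $\pardeg E_\ell<0<\pardeg E_0$, so $\deg U\leq\pardeg U<0$. Hence
\[
 h^1(C,U)\geq(g-1)\rk U-\deg U\geq2 .
\]
Every such critical manifold thus has real index at least four. It follows that $H^j(\cM,\R)\cong H^j(\mathcal N,\R)$ for $j\leq2$. The space $\mathcal N$ is connected, and it has a universal bundle by \cite[Proposition~3.2]{BY99}. Biswas and Raghavendra \cite{BR96} show that its rational cohomology is generated by the K\"unneth components of the characteristic classes of the projective universal bundle and by the Chern classes of the Hom bundles between terms of the flags. The generators of degree two lie in the span of $\Theta$ and the $\lambda_i^{(k)}$, and there are none of degree one.
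\end{proof}

\begin{theorem}\label{thm:cone}
Suppose that $g\geq2$ or that the data have type $D_4$, and let $\alpha$ lie in a chamber $\cC$. The K\"ahler classes of $\cM(\alpha,\sigma)$ are exactly the classes $4\pi^2t\,\kappa(\alpha')$ with $t>0$ and $\alpha'\in\cC$. Each contains a complete compatible form, unique up to the flows $e^X$. The resulting hyperk\"ahler manifold is $\cM(\alpha',\sigma/t)$ with its Hitchin metric multiplied by $t$.
\end{theorem}

\begin{proof}
Let $t>0$ and $\alpha'\in\cC$. The isomorphism $\cM(\alpha',\sigma)\to\cM(\alpha',\sigma/t)$ given by $\varphi\mapsto\varphi/t$ pulls $\Omega$ back to $\Omega/t$. So $t$ times the pullback of $\omega_1$ is a complete compatible form on $\cM$. Its class is $4\pi^2t\,\kappa(\alpha')$ by Theorem~\ref{thm:periods}. Uniqueness is Theorem~\ref{thm:torelli} for $\cM(\alpha',\sigma/t)$.

Conversely, take any K\"ahler class. By Lemma~\ref{lem:span} it is $4\pi^2t\,\Theta$ plus a combination of the $\lambda_i^{(k)}$. On a general Hitchin fiber, which has positive dimension, the $\lambda_i^{(k)}$ vanish and $4\pi^2\Theta=[\omega_1]$. Hence $t>0$. Since $\sum_k\lambda_i^{(k)}=0$, we can write the class as $4\pi^2t\,\kappa(\alpha')$ with $\alpha'$ satisfying \eqref{eq:degree}. It is positive on all the curves of Lemma~\ref{lem:curves}, so $\alpha'\in\cC$.
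\end{proof}

\subsection{Gravitational Instantons of Type \texorpdfstring{$D_4$}{D4}}

By Theorem~\ref{thm:cone}, the modularity conjecture in this type is a question about complex symplectic surfaces alone.

\begin{corollary}\label{cor:D4}
After a rescaling and a hyperk\"ahler rotation, every ALG gravitational instanton of cone angle $\pi$ is triholomorphically isometric to a space $\cM(\alpha,\sigma)$ of type $D_4$ with its Hitchin metric, for some generic $\alpha\in\cW_\sigma$.
\end{corollary}

\begin{proof}
By Chen and Chen \cite[Theorems~1.2--1.4]{CC21}, after a rotation the instanton $M$ is the complement of a fiber of type $\mathrm I_0^*$ in a rational elliptic surface with a section, and its holomorphic symplectic form is algebraic. Place this fiber at $u=\infty$. The Weierstrass equation is then $y^2=c(x,u)$, where $c$ has total degree three, is monic in $x$, and has a leading form with distinct roots.

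Every plane curve has a symmetric linear determinantal equation \cite[Remark~4.4]{Bea00}. So $c=\det(xS_1+uS_2+S_3)$ for symmetric $3\times3$ matrices $S_j$. The conic defined by $S_1$ is smooth, and we identify it with $C=\CP^1$. The quadratic forms $S_2$ and $S_3$ restrict to binary quartics $Q_0$ and $Q$ on $C$. Since $\det(xS_1+uS_2)$ has distinct roots, $Q_0$ has four distinct zeros. Let $D$ be this set.

Up to an affine change of $x$ and a constant factor, $c$ is the resolvent cubic of $Q+uQ_0$. So the curve
\begin{equation}\label{eq:pencil}
 y^2=Q(z)+uQ_0(z)
\end{equation}
over $\C(u)$ has Jacobian $y^2=c(x,u)$. It has a rational point over each point of $D$. It is therefore isomorphic to its Jacobian and to every component of its Picard scheme.

Let $\pm\sigma_i$ be the residues of $\sqrt Q\,dz/Q_0$ at the points of $D$, and choose any generic $\alpha$. The spectral curves of $\cM(\alpha,\sigma)$ form the pencil \eqref{eq:pencil}. By the spectral correspondence \cite{BNR89}, $M$ and $\cM(\alpha,\sigma)$ have isomorphic generic fibers over the $u$-line. Both surfaces are connected and proper over this line. Both are relatively minimal, since their canonical bundles are trivial. Hence they are isomorphic.

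The ratio of the two symplectic forms is an invertible polynomial in $u$, so it is constant. Multiplying $\varphi$ and $\sigma$ by a complex number makes the ratio $1$. The instanton metric is now a complete compatible metric on $\cM(\alpha,\sigma)$, and Theorem~\ref{thm:cone} applies.
\end{proof}

Together with \cite{Cao26a,Cao26b}, this gives the modularity conjecture, up to scale, for all eleven types of ALG and ALG$^*$ gravitational instantons.

\end{document}
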